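\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]

\title{Generic density of essential stationary geodesic nets via repelling points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, finite-dimensional proof of Talipov's theorem that, for a generic metric on a closed manifold of dimension at least $3$, the stationary geodesic nets that are not unions of closed geodesics fill a dense set. The nets come from configurations of repelling points. No min-max theory and no bumpy metrics theorem is used. The proof also works on surfaces, and it produces nets that contain no closed geodesic at all.
\end{abstract}

\section{Introduction}

Closed geodesics exist on every closed Riemannian manifold~\cite{LyusternikFet}, and one may ask how much of the manifold they fill. Irie~\cite{Irie} showed that they fill a dense subset of a closed surface with a generic metric. His argument rests on embedded contact homology and is specific to surfaces. In higher dimensions the question has been studied for a larger class of critical points of length.

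A \textit{stationary geodesic net} is a finite graph made of geodesic arcs, each with a positive integer multiplicity, which is in equilibrium when the multiplicities are regarded as tensions. Liokumovich and Staffa~\cite{LiokumovichStaffa} proved that such nets fill a dense set for a generic metric, in analogy with the theorem of Irie, Marques and Neves on minimal hypersurfaces~\cite{IrieMarquesNeves}. Their proof combines Almgren--Pitts min-max theory with Staffa's Structure and Bumpy Metrics Theorems~\cite{Staffa}. It does not exclude the possibility that all the nets it finds are unions of closed geodesics.

A net that is not such a union is called \textit{essential}. Examples on certain open sets of metrics are due to Hass and Morgan~\cite{HassMorgan} and to Cheng~\cite{Cheng}. Talipov~\cite{Talipov} proved that essential nets are generically dense in dimension at least $3$. He starts from the results of~\cite{LiokumovichStaffa,Staffa} and deforms the metric so that two closed geodesics become an eyeglass or a twisted figure-eight, according to whether they are disjoint or not. We prove his theorem directly, in a somewhat stronger form.

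\medskip
\textbf{Main Theorem.} On a closed manifold $M$ of dimension $n\ge2$, a $C^\infty$-generic Riemannian metric has the following property: the embedded stationary geodesic nets that contain no closed geodesic have dense union. In particular, the essential embedded stationary geodesic nets have dense union.
\medskip

For $n\ge3$ the last assertion is the Main Theorem of~\cite{Talipov}. Nabutovsky and Parsch~\cite[Problem~2.0.1]{NabutovskyParsch} asked whether every closed Riemannian manifold carries a stationary net containing no closed geodesic. The answer is thus affirmative for generic metrics in every dimension $n\geq 2$. As in~\cite{LiokumovichStaffa,Talipov}, no bound on the multiplicities is asserted.

\textbf{Outline.}
Section~\ref{sec-2} fixes notation and Section~\ref{sec-3} contains the proof, which needs only the implicit function theorem and basic properties of geodesics. We place many points in $M$ and minimize a repulsive energy. The points spread over $M$ and the forces on each of them cancel, so the segments between interacting points form a stationary net with positive \emph{real} weights. A small conformal change makes this equilibrium nondegenerate. It then survives all small changes of the metric and of the weights, and we may take the weights rational with distinct subset sums. Finally we clear denominators and subtract closed geodesics until none is left. Because the subset sums are distinct, the remaining net still passes through the points.

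Several ingredients are borrowed. That critical points of an energy carry equilibrium stresses is a standard principle of rigidity theory; see Connelly~\cite{Connelly} and, for hard spheres, Baryshnikov, Bubenik and Kahle~\cite[Section~4]{BBK}. The conformal change is adapted from~\cite[Proposition~2.3]{IrieMarquesNeves}. Finite-dimensional models of nets appear in~\cite[Section~5]{ChodoshMantoulidis}, and subdivision into an embedded net in~\cite[Lemma~2.5]{LiokumovichStaffa}. Talipov also obtains multiplicities by making a real parameter rational.

\section{Geodesic nets}\label{sec-2}

We may assume that $M$ is connected. Let $\mathcal M$ be the space of smooth metrics on $M$ with the $C^\infty$ topology. A property is \textit{generic} if it holds on a countable intersection of open dense subsets of the Baire space $\mathcal M$.

\begin{definition}
An \textit{embedded geodesic net} is a finite graph embedded in $M$ whose edges are geodesic arcs with positive integer multiplicities. For a vertex $y$ and a unit vector $u\in T_yM$, let $\theta(u)$ be the multiplicity of the edge leaving $y$ in the direction $u$, or $0$ if there is no such edge. We call $\theta(u)-\theta(-u)$ the \textit{jump} at $u$.
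\end{definition}

\begin{definition}
The net is \textit{stationary} if $\sum_u\theta(u)\,u=0$ at every vertex.
\end{definition}

By the first variation formula this is the notion used in~\cite{LiokumovichStaffa,Talipov}. Stationarity depends only on the jumps, since
\begin{equation}\label{eq:jump}
2\sum_u\theta(u)\,u=\sum_u\bigl(\theta(u)-\theta(-u)\bigr)\,u .
\end{equation}

We recall some standard consequences of the inverse function theorem for the exponential map. Every $g\in\mathcal M$ has an open neighborhood $\mathcal V$ on which the injectivity radius is greater than some $r>0$. If $h\in\mathcal V$ and $0<d_h(y,z)<r$, there is a unique minimizing segment $[y,z]_h$. The segment and its length $d_h(y,z)$ are smooth in $(y,z)$, with all derivatives continuous in $(h,y,z)$. Along a smooth path of metrics $h_t$ they are smooth in $(t,y,z)$.

Let $E$ be a set of unordered pairs $ij$ of distinct indices in $\{1,\dots,N\}$, and let $w\in(0,\infty)^E$. Call $x\in M^N$ \textit{admissible} for $h$ if the points $x_i$ are distinct and $d_h(x_i,x_j)<r$ for all $ij\in E$. This is an open condition on $(h,x)$. On admissible configurations the weighted length
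\[
L_{h,w}(x)=\sum_{ij\in E}w_{ij}\,d_h(x_i,x_j)
\]
is smooth. If $u_{ij}\in T_{x_i}M$ is the initial unit tangent of $[x_i,x_j]_h$, then $x$ is a critical point of $L_{h,w}$ exactly when
\begin{equation}\label{eq:balance}
\sum_{j:\ ij\in E}w_{ij}\,u_{ij}=0\qquad\text{for every } i .
\end{equation}

The segments $[x_i,x_j]_h$, $ij\in E$, may cross or overlap. By uniqueness of minimizing segments, two of them are disjoint, meet in one point, or meet in a common subsegment. The \textit{nodes} of $x$ are the points $x_i$ together with these one-point intersections. There are finitely many nodes, and near any other of its points the union of the segments is a single geodesic arc.

\section{Proof of Main Theorem}\label{sec-3}

\begin{proposition}\label{prop}
Let $n\ge2$. For a nonempty open set $U\subset M$, let $\mathcal M_U$ be the set of metrics admitting an embedded stationary geodesic net that meets $U$ and contains no closed geodesic. Then the interior of $\mathcal M_U$ is dense in $\mathcal M$.
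\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop}]
Fix $g\in\mathcal M$ and take $r$ and $\mathcal V$ as in Section~\ref{sec-2}. Since $\mathcal V$ may be taken arbitrarily small, it suffices to find a nonempty open subset of $\mathcal V$ contained in $\mathcal M_U$. When the metric is omitted from the notation, it is $g$.

Choose $\delta\in(0,r/2)$ so small that
\begin{itemize}
\item[(a)] $U$ contains a ball of radius $\delta$;
\item[(b)] whenever $u\in T_yM$ is a unit vector and $d\bigl(z,\exp_y(ru/2)\bigr)<\delta$, the segment $[y,z]$ leaves $y$ at an angle less than $\pi/4$ with $u$.
\end{itemize}
In (b) we have $0<d(y,z)<r$, and the condition holds for small $\delta$ by compactness of the unit tangent bundle.

\medskip\noindent\textbf{Step 1: an equilibrium with real weights.}
Choose $N$ so that $M$ is covered by $N-1$ sets of diameter at most $\delta/2$. Let $\phi(s)=\max(r-s,0)^k$, where $k\ge2$ is so large that
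\begin{equation}\label{eq:steep}
\phi(\delta/2)>N\phi(\delta).
\end{equation}
Let $p=(p_1,\dots,p_N)$ minimize the continuous function
\[
\mathcal E(x)=\sum_{i<j}\phi\bigl(d(x_i,x_j)\bigr)
\]
on the compact manifold $M^N$. Since $r$ is less than the injectivity radius, $\phi\circ d$ is $C^1$ off the diagonal of $M\times M$.

\emph{Every ball of radius $\delta$ contains some $p_i$.} By the choice of $N$, some $p_l$ is at distance at most $\delta/2$ from another of the points, so the terms of $\mathcal E(p)$ involving $p_l$ add up to at least $\phi(\delta/2)$. If an open ball of radius $\delta$ contained none of the points, moving $p_l$ to its center would bring this sum down to at most $N\phi(\delta)$. By~\eqref{eq:steep} this contradicts minimality.

\emph{The points $p_i$ are distinct.} Suppose that $p_i$ coincides with $q\ge1$ of the others, and move it for time $s$ along a unit speed geodesic. The energy changes by $q\phi'(0)|s|+cs+o(s)$ for some constant $c$. As $\phi'(0)<0$, the change is negative for small $s$ of a suitable sign, again contradicting minimality.

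Hence $\mathcal E$ is differentiable at $p$. Set
\[
E=\{ij:\ 0<d(p_i,p_j)<r\},\qquad w_{ij}=-\phi'\bigl(d(p_i,p_j)\bigr)>0\quad(ij\in E).
\]
The set $E$ is fixed from now on. By the chain rule $dL_{g,w}(p)=-d\mathcal E(p)=0$, so $p$ is an admissible critical point of $L_{g,w}$.

By (a) we may assume that $p_1\in U$. Applying (b) to two orthonormal vectors at $p_i$, we also see that
\begin{equation}\label{eq:two}
\text{for each $i$, two of the vectors $u_{ij}$, $ij\in E$, are linearly independent.}
\end{equation}

\medskip\noindent\textbf{Step 2: nondegeneracy.}
Let $X$ be the union of the segments $[p_i,p_j]$, $ij\in E$. On each segment pick a point $z_{ij}$ that is not a node. The function $d(\cdot,X)^2$ is smooth near these points. Multiplying it by a cutoff, we obtain a smooth function $f\ge0$ on $M$ that vanishes on $X$ and equals $d(\cdot,X)^2$ near each $z_{ij}$. For small $t$ put
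\[
g_t=(1+tf)^2g .
\]
If $t\ge0$, then $g_t\ge g$ with equality on $X$, so $L_{g_t,w}\ge L_{g,w}$ with equality at $p$. Thus $p$ is a critical point of $L_{g_t,w}$. Let $H_t$ be the Hessian of $L_{g_t,w}$ at $p$, and write $H_t=H_0+tQ+O(t^2)$.

We claim that $Q$ is positive definite. Since geodesics are critical for length with fixed endpoints, the motion of the segments with $t$ does not contribute to the first derivative of their lengths. Therefore
\[
\frac{\partial}{\partial t}\Big|_{t=0}L_{g_t,w}(x)=\sum_{ij\in E}w_{ij}\int_{[x_i,x_j]}f\,ds ,
\]
and $Q$ is the Hessian of the right-hand side at $x=p$. Both $f$ and $df$ vanish on $X$, so for $v=(v_1,\dots,v_N)\in T_pM^N$ we get
\[
Q(v,v)=\sum_{ij\in E}w_{ij}\int_{[p_i,p_j]}\operatorname{Hess}f\,(J_{ij},J_{ij})\,ds ,
\]
where $J_{ij}$ is the Jacobi field along $[p_i,p_j]$ with end values $v_i$ and $v_j$. Each integrand is nonnegative, because $f$ attains its minimum on $X$. Near $z_{ij}$ the integrand equals $2|J_{ij}^\perp|^2$, where $\perp$ denotes the component normal to the segment. If $Q(v,v)=0$, then each Jacobi field $J_{ij}^\perp$ vanishes on an interval, and hence identically. So $v_i$ is a multiple of $u_{ij}$ whenever $ij\in E$, and~\eqref{eq:two} gives $v=0$. This proves the claim.

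Write $T_pM^N=T_+\oplus T_-$, with $H_0$ positive semidefinite on $T_+$ and negative definite on $T_-$. For small $t>0$ the form $H_t$ is positive definite on $T_+$ and negative definite on $T_-$, so it is nondegenerate. Fix such a $t$ with $g_t\in\mathcal V$.

\medskip\noindent\textbf{Step 3: integer weights.}
Apply the implicit function theorem to the equation $dL_{h,w'}(x)=0$, with finite-dimensional unknown $x$ near $p$ and continuous parameter $(h,w')$ near $(g_t,w)$. It gives open neighborhoods $\mathcal W\subset\mathcal V$ of $g_t$ and $W\subset(0,\infty)^E$ of $w$ such that, for all $h\in\mathcal W$ and $w'\in W$, the function $L_{h,w'}$ has an admissible critical point $x$ with $x_1\in U$.

Choose a rational point $w'\in W$ outside the finitely many hyperplanes $\sum_{ij\in A}w'_{ij}=\sum_{ij\in B}w'_{ij}$, where $A$ and $B$ are distinct subsets of $E$. Clearing denominators does not change the critical points. We obtain positive integers $m_{ij}$ with
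\begin{equation}\label{eq:sums}
\sum_{ij\in A}m_{ij}\ne\sum_{ij\in B}m_{ij}\qquad\text{for all distinct } A,B\subset E,
\end{equation}
such that for every $h\in\mathcal W$ the function $L_{h,m}$ has an admissible critical point $x$ with $x_1\in U$.

\medskip\noindent\textbf{Step 4: removing closed geodesics.}
Fix such $h$ and $x$, and work in the metric $h$. Cut the segments $[x_i,x_j]_h$, $ij\in E$, at all nodes. Give each resulting arc the sum of the weights $m_{ij}$ of the segments containing it. This is an embedded geodesic net. A segment with a vertex $y$ in its interior contributes equally to two opposite directions at $y$, so the net is stationary by~\eqref{eq:balance}. For the same reason, if $1l\in E$ and $u=u_{1l}$, then
\[
\theta(u)-\theta(-u)=\sum_{j:\ u_{1j}=u}m_{1j}\;-\sum_{j:\ u_{1j}=-u}m_{1j}.
\]
Such an $l$ exists by~\eqref{eq:two}. The two sums run over disjoint sets and the first set is nonempty, so by~\eqref{eq:sums} the net has a nonzero jump at $x_1$.

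Suppose that the net contains a closed geodesic. Its image is a union of edges, and at each vertex these edges leave in pairs of opposite directions. Lower the multiplicity of each of these edges by one, and delete the edges whose multiplicity becomes zero. No jump changes, so the net remains stationary by~\eqref{eq:jump}. The sum of the multiplicities decreases, so after finitely many repetitions no closed geodesic is left.

There is still a nonzero jump at $x_1$, so some remaining edge ends at $x_1\in U$. After discarding isolated vertices we have an embedded stationary geodesic net that meets $U$ and contains no closed geodesic. Hence $\mathcal W\subset\mathcal M_U$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Take nonempty open sets $U_1,U_2,\dots$ forming a basis for the topology of $M$. By Proposition~\ref{prop}, a generic metric lies in every $\mathcal M_{U_i}$. For such a metric each $U_i$ meets an embedded stationary geodesic net that contains no closed geodesic, and every such net is essential.
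\end{proof}

\end{document}
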